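\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\cor}{\operatorname{cor}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PGO}{\operatorname{PGO}}
\newcommand{\iso}{\cong}

\title{On the Failure of the Norm Principle in Type $D$}
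\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the norm principle for reductive groups is false. There are
counterexamples of type $D_n$ for every even $n \ge 4$, in every
characteristic other than $2$, and for field extensions of every degree
$d \ge 2$. We compute the relevant norm by writing it as a power of a class
defined over the base field. The obstruction is then a congruence in the
Gaussian integers.
\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns the \emph{norm principle} for reductive groups. Let $K$
be a field, $R$ a connected reductive $K$-group and $\phi: R \to C$ a
homomorphism to a commutative algebraic group. For a finite separable extension
$L/K$ there is a norm map $N_{L/K}: C(L) \to C(K)$, and the principle asserts
that
\begin{equation} \label{eq:NP}
  N_{L/K}\big(\phi(R(L))\big) \subset \phi(R(K)).
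\end{equation}
The classical instances are Scharlau's theorem on multipliers of quadratic
forms and Knebusch's theorem on spinor norms. Gille \cite{gille-R} and Merkurjev
\cite{merkurjev-NP} proved the principle for elements that are
R-equivalent to the identity, and hence for rational groups. Barquero and
Merkurjev \cite{BM} proved it whenever the Dynkin diagram of $R$ has no
component of type $D_n$ ($n \ge 4$), $E_6$ or $E_7$. In type $D_n$ there are
reductions from a complete discretely valued field to its residue field, for
quadratic forms \cite{BCM} and for skew-hermitian forms over quaternion algebras
\cite{soofiani}. To our knowledge the general question has stayed open.

We answer it in the negative. Let $F$ be a field of characteristic not $2$, let
$n \ge 4$ be even and let $d \ge 2$. We construct a finitely generated extension
$K/F$, a separable field extension $L/K$ of degree $d$, and a homomorphism
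$\phi: R \to \Gm \times \Gm$ for which \eqref{eq:NP} fails. The derived group of
$R$ is simply connected of inner type $D_n$. See Theorem \ref{thm:final}. By
\cite{BM} there is no counterexample of semisimple rank less than $4$, so the
case $n=4$ is as small as possible.

\paragraph{Organisation.}

Section \ref{sec:tori} is about tori. Its main result, Proposition
\ref{prop:split-in-degree-two}, produces a torsor whose image under a prescribed
morphism splits over a quadratic extension, and which otherwise behaves like a
generic torsor.

In Section \ref{sec:lattice} we choose a subgroup
$\Delta \iso \ZZ/4 \times \ZZ/2$ of the Weyl group of $D_n$. We show that certain
maps from the weight lattice to the root lattice do not factor through
permutation lattices (Proposition \ref{prop:not-qt}).

In Section \ref{sec:normalizer} we combine these results. We obtain a group of
type $D_n$ with a maximal torus whose normalizer violates the norm principle
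(Proposition \ref{prop:normalizer}).

In Section \ref{sec:specialization} we twist this group over a rational function
field. We prove that rational points of the twisted adjoint group specialize to
points of the normalizer (Proposition \ref{prop:specialization}).

Section \ref{sec:counterexample} deduces the counterexample, first in degree $2$
and then in all degrees. Appendix \ref{sec:app} contains a proof of the
property of generic torsors on which Section \ref{sec:tori} rests.

\paragraph{Notations and conventions.}

All fields have characteristic different from $2$. We write $k_s$ for a
separable closure of $k$ and $\Gamma_k$ for its Galois group. Cohomology groups
of commutative algebraic groups are written additively. A \emph{lattice} is a
free abelian group of finite rank. The character lattice of a torus $T$ is
$\hat T$, and $f^*$ is the map on characters induced by a morphism of tori $f$.

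If $G$ is a simply connected semisimple $k$-group with centre $\mu$, we put
$\bar G = G/\mu$ and write $\partial$ or $\partial_G$ for the connecting map in
the exact sequence of pointed sets
\begin{equation} \label{eq:exact}
  \bar G(k) \xrightarrow{\partial} H^1(k,\mu) \to H^1(k,G).
\end{equation}
For twisting and for algebras with involution our reference is \cite{KMRT}.

\paragraph{Credits.}

Our computation of the norm has an analogue in Bachmann's work on units in Grothendieck--Witt rings
\cite{bachmann}, as explained below. We use none of the theorems of that paper.
The relation between torsors and permutation lattices goes back to
Colliot-Th\'el\`ene and Sansuc \cite{CTS}, and Lemma \ref{lemm:generic} is
essentially Merkurjev's description of the period of a generic torsor
\cite{merkurjev-periods}. Proposition \ref{prop:split-in-degree-two} is an
analogue for tori of the computation of the Brauer kernel of a Weil restriction
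of a Severi--Brauer variety \cite{MT}. The twist in Section
\ref{sec:specialization} is a loop torsor in the sense of \cite{GP}, and its
analysis is an instance of the fixed point method of \cite{RY}. Similar generic
orthogonal sums were used to control similitudes in \cite{gille-nonrational}
and \cite{QT}.

\paragraph{Norms as powers.}

Bachmann observed that if $x \in GW(k)$ and $A/k$ is finite \'etale, then the
multiplicative transfer $N_{A/k}(x|_A)$ depends on $A$ only through its trace
form. He therefore treats it as a \emph{power} of $x$, with exponent the trace
form, and computes such powers in degree $2$. The norm of a class which comes
from the base can thus be studied on the base, with the extension reduced to an
exponent.

The norm principle is about classes which need not come from the base. In
cohomological form it says that $\cor_{l/k}(\partial g) \in \partial \bar G(k)$
for $g \in \bar G(l)$. Our plan is to arrange that $\partial g$ comes from the
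base after it is pushed into a maximal torus $T$. This happens if $g$ normalizes
$T$ and its image $w$ in the Weyl group is defined over $k$. The lifts of $w$ to
$G$ then form a $T$-torsor over $k$, with class $\xi$ say, and $\partial g$ maps
to $\xi|_l$. In this setting the exponent is simply the degree. So for $l/k$
quadratic the norm of $\partial g$ maps to $2\xi$, whatever $l$ is. Proposition
\ref{prop:split-in-degree-two} supplies a converse: for a suitable choice of
$l$, the existence of $g$ imposes no relation over $k$ beyond the one dictated by
this exponent.

There are now two competing squares. One is $2\xi$. The other is the class of the
torsor of lifts of $w^2$, where one would expect a norm of $g$ to live. We choose
$w$ to act on a plane of characters as multiplication by $i = \sqrt{-1}$. On this
plane the two squares are described by the numbers $2(i-1)$ and $i^2-1$. For the
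classes to agree, these numbers would have to be congruent modulo $4$ in
$\ZZ[i]$. They are not, and no other rational element of the Weyl group does
better than $w^2$.

\paragraph{From the normalizer to the group.}

This only shows that the norm is not realized in the normalizer of $T$. To
exclude the other points of $\bar G$, we find commuting involutions
$z_1, \dots, z_m$ in $T/\mu$ which are rational, commute with $g$, and have
centralizer contained in the normalizer of $T$. We twist $G$ by letting the
automorphism $\sqrt{t_j} \mapsto -\sqrt{t_j}$ act through $z_j$, for new
variables $t_j$. The point $g$ survives the twist. On the other hand every
rational point of the twisted adjoint group can be specialized at $t=0$, and its
specialization commutes with the $z_j$.

\paragraph{Remark on the remaining types.}

We do not decide the norm principle for $D_n$ with $n$ odd, for $E_6$ and $E_7$,
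or for the groups attached to quadratic forms. In view of \cite{BCM, soofiani},
a specialization argument like ours should not be expected to reach the first
and the last of these cases. The norm principle for extensions of odd degree is
used in \cite{bhaskhar} to approach Serre's injectivity question. Our theorem
includes such extensions, but it does not give a counterexample to Serre's
question.

\section{Torsors which split in degree $2$}
\label{sec:tori}

\subsection{Quasi-trivial maps}

Let $\Gamma$ be a finite group. A \emph{permutation lattice} is a
$\Gamma$-lattice with a basis permuted by $\Gamma$.

\begin{defn}
A homomorphism of $\Gamma$-lattices is \emph{quasi-trivial} if it factors
$\Gamma$-equivariantly through a permutation lattice.
\end{defn}

Let $f$ be a morphism of tori which split over a Galois extension with group
$\Gamma$. If $f^*$ is quasi-trivial, then $f$ factors through a product of Weil
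restrictions of $\Gm$. By Hilbert's Theorem 90, $f$ then induces the zero map on
$H^1$ over every field extension.

Let $M'$ and $M$ be $\Gamma$-lattices. Given a subgroup $H \subset \Gamma$ and
elements $a \in M^H$, $y \in \Hom(M', \ZZ)^H$, we define
\[ [a,y]_H^\Gamma: M' \to M, \qquad
   b \mapsto \sum_{s \in \Gamma/H} y(s^{-1}b)\, sa. \]

\begin{lemm} \label{lemm:qt}
The quasi-trivial maps $M' \to M$ are the finite sums of maps
$[a,y]_H^\Gamma$.
\end{lemm}
\begin{proof}
A permutation lattice is a direct sum of lattices $\ZZ[\Gamma/H]$. We have
\[ \Hom_\Gamma(M', \ZZ[\Gamma/H]) = \Hom(M',\ZZ)^H \quad\text{and}\quad
   \Hom_\Gamma(\ZZ[\Gamma/H], M) = M^H, \]
and the composite of the maps corresponding to $y$ and $a$ is $[a,y]_H^\Gamma$.
\end{proof}

\subsection{The construction}

In this subsection $E_0/k_0$ is a finite Galois extension with group $\Delta$,
and $l_0/k_0$ is a quadratic field extension not contained in $E_0$.

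\begin{prop} \label{prop:split-in-degree-two}
Let $p: S_0 \to S_1$ be a morphism of $k_0$-tori split by $E_0$, and suppose that
$2p^*$ is a quasi-trivial map of $\Delta$-lattices. Then there are a finitely
generated regular field extension $k/k_0$ and a class $\eta \in H^1(k, S_0)$ with
the following properties.
\begin{enumerate}[(i)]
\item The class $p_*\eta$ vanishes over the quadratic extension
  $l = l_0 \otimes_{k_0} k$ of $k$.
\item Let $f: S_0 \to T$ be a morphism of $k_0$-tori split by $E_0$. If
  $f_* \eta = 0$, then $f^*$ is a quasi-trivial map of $\Delta$-lattices.
\end{enumerate}
\end{prop}
\begin{proof}
Put $M = \hat S_0$ and $M' = \hat S_1$. Write $2p^*$ as a composite
\[ M' \xrightarrow{\alpha} \Pi \xrightarrow{\beta} M \]
with $\Pi$ a permutation $\Delta$-lattice. We may assume that $\alpha$ is
injective with torsion-free cokernel $B$. Indeed, the dual of a surjection from a
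free $\ZZ[\Delta]$-module onto $\Hom(M',\ZZ)$ is a $\ZZ$-split embedding of $M'$
into a permutation lattice. We add this embedding to $\alpha$ as a second
component, and extend $\beta$ by zero.

Let $\Gamma = \Gal(E_0 l_0/k_0) = \Delta \times \langle c \rangle$, where
$\Delta$ fixes $l_0$ and $c$ fixes $E_0$. Thus $c$ acts trivially on $M$, $M'$
and $\hat T$.

\paragraph{Step 1.} \emph{An auxiliary lattice.}
Put
\[ \Lambda = (M \oplus \Pi \oplus \Pi)\,/\,
   \{ (p^*(b+b'), -\alpha(b), -\alpha(b')) \mid b, b' \in M' \}. \]
We let $\Delta$ act diagonally, and let $c$ exchange the two copies of $\Pi$.
With $\nu(a) = (a,0,0)$ we have an exact sequence of $\Gamma$-modules
\[ 0 \to M \xrightarrow{\nu} \Lambda \to B \oplus B \to 0, \]
so $\Lambda$ is a lattice. Because $\beta\alpha = 2p^*$, there is a well-defined
$\Gamma$-equivariant map
\[ \psi: \Lambda \to M, \qquad (a,x,x') \mapsto 2a + \beta(x) + \beta(x'). \]
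It satisfies
\begin{equation} \label{eq:psi}
  \psi \nu = 2 \qquad\text{and}\qquad \psi(\Lambda^c) \subset 2M.
\end{equation}
The first formula is clear. For the second, an element of $\Lambda$ fixed by $c$
maps to the diagonal of $B \oplus B$. It therefore has a representative
$(a,x,x)$, and $\psi$ sends it to $2(a + \beta(x))$.

Let $S$ be the $k_0$-torus with character lattice $\Lambda$, and let
$\pi: S \to S_0$ be the morphism with $\pi^* = \nu$. Let $k$ and
$\tau \in H^1(k,S)$ be as in Lemma \ref{lemm:generic}, applied to the extension
$E_0l_0/k_0$. We put $\eta = \pi_* \tau$.

\paragraph{Step 2.} \emph{Proof of (i).}
For $b \in M'$ we have $\nu p^*(b) = (0, \alpha(b), 0)$ in $\Lambda$. Hence
$(p\pi)^*$ factors through $\Pi$ as a map of $\Delta$-lattices. Since
$\Delta = \Gal(E_0l_0/l_0)$, the class $p_* \eta = (p\pi)_*\tau$ vanishes over
$l$.

\paragraph{Step 3.} \emph{Proof of (ii).}
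Suppose that $f_*\eta = 0$. By Lemmas \ref{lemm:generic} and \ref{lemm:qt}, the
map $\nu f^*: \hat T \to \Lambda$ is a sum of maps $[x,y]_H^\Gamma$ with
$x \in \Lambda^H$. Composing with $\psi$, we write $2f^*$ as a sum of maps
$[\psi(x), y]_H^\Gamma$. Consider one of these, and let $\bar H$ be the image of
$H$ under the projection $\Gamma \to \Delta$. Both $\psi(x)$ and $y$ are fixed by
$\bar H$.

If $c \notin H$, then $\Gamma/H \to \Delta/\bar H$ is two-to-one, and so
\[ [\psi(x), y]_H^\Gamma = 2\,[\psi(x), y]_{\bar H}^\Delta. \]
If $c \in H$, then $\Gamma/H \to \Delta/\bar H$ is bijective. In this case
$\psi(x) = 2a$ by \eqref{eq:psi}, where $a \in M^{\bar H}$ because $M$ is
torsion-free. Thus
\[ [\psi(x), y]_H^\Gamma = 2\,[a, y]_{\bar H}^\Delta. \]
So $2f^*$ is twice a quasi-trivial map of $\Delta$-lattices. As
$\Hom(\hat T, M)$ is torsion-free, $f^*$ is quasi-trivial.
\end{proof}

\begin{rmk}
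Property (i) forces $2p_*\eta = \cor_{l/k}(p_*\eta|_l) = 0$. By (ii), the
hypothesis on $2p^*$ is therefore necessary.
\end{rmk}

\section{The lattice $D_n$}
\label{sec:lattice}

From now on $n = 2m$ with $m \ge 2$. Let $e_1, \dots, e_n$ be the standard basis
of $\QQ^n$, with the standard inner product $(-,-)$. The root lattice and the
weight lattice of type $D_n$ are
\[ Q = \{ a \in \ZZ^n \mid a_1 + \dots + a_n \text{ is even} \}, \qquad
   P = \ZZ^n + \ZZ \cdot \tfrac12(e_1 + \dots + e_n). \]
The inner product identifies $\Hom(P,\ZZ)$ with $Q$. The Weyl group $W$ consists
of the signed permutations with an even number of sign changes. For $v \in W$ we
have $(v-1)P \subset Q$.

Define $w, \gamma \in W$ by
\begin{align*}
 w:&\quad e_1 \mapsto e_2 \mapsto -e_1, \qquad e_3 \mapsto e_4 \mapsto -e_3,
   \qquad e_{2j-1} \leftrightarrow e_{2j} \quad (3 \le j \le m), \\
 \gamma:&\quad e_1 \mapsto e_1, \qquad e_2 \mapsto e_2, \qquad
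   e_a \mapsto -e_a \quad (3 \le a \le n).
\end{align*}
These elements commute and generate a group
$\Delta = \langle w \rangle \times \langle \gamma \rangle \iso \ZZ/4 \times \ZZ/2$.
We write $W^\Delta$ for the centralizer of $\Delta$ in $W$. It contains $w$.

The fixed space of $\gamma$ is the plane $\QQ e_1 + \QQ e_2$. We identify it with
$\QQ(i)$ by $e_1 \mapsto 1$, $e_2 \mapsto i$. Then $w$ acts on it as
multiplication by $i$. A $\Delta$-equivariant endomorphism $f$ of $\QQ^n$
preserves this plane and commutes with $w$. So it acts on the plane as
multiplication by a number
\[ \kappa(f) \in \QQ(i). \]
The map $\kappa$ is additive. If $v \in W^\Delta$, then $\kappa(v) = v(e_1)$ is
a power of $i$.

\begin{lemm} \label{lemm:lattice-basics}
\begin{enumerate}[(i)]
\item We have $P^\Delta = 0$.
\item The map of $\Delta$-lattices $2(w-1): Q \to Q$ is quasi-trivial.
\end{enumerate}
\end{lemm}
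\begin{proof}
(i) The element $w$ has no nonzero fixed vector in the fixed space of $\gamma$.

(ii) Let $\Pi$ be the permutation lattice on the $2n$ symbols $[\pm e_a]$. The
map in question is the composite
\[ Q \subset \ZZ^n \to \Pi \to \ZZ^n \xrightarrow{w-1} Q, \]
where the two middle maps are $e_a \mapsto [e_a] - [-e_a]$ and
$[\pm e_a] \mapsto \pm e_a$.
\end{proof}

\begin{lemm} \label{lemm:mod-4}
If $f: P \to Q$ is a quasi-trivial map of $\Delta$-lattices, then
$\kappa(f) \in 4\ZZ[i]$.
\end{lemm}
\begin{proof}
By Lemma \ref{lemm:qt} we may assume that $f = [a,y]_H^\Delta$ with
$a, y \in Q^H$. Let $a', y' \in \ZZ[i]$ be the orthogonal projections of $a, y$ to
the plane $\QQ(i)$. For $z \in \QQ(i)$ the vector $f(z)$ equals its own
projection, so
\[ f(z) = \sum_{s \in \Delta/H} (sy', z)\, sa'. \]
If $H$ acts nontrivially on the plane, then $a' = 0$ and $\kappa(f) = 0$.
Otherwise $H \subset \langle \gamma \rangle$. Since
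$(y',z) = \operatorname{Re}(z\,\overline{y'})$, we have
$\sum_{r=0}^3 (i^r y', z)\, i^r = 2z\,\overline{y'}$, and hence
\[ \kappa(f) = \frac{4}{|H|}\, a'\, \overline{y'}. \]
If $H = 1$, this lies in $4\ZZ[i]$. If $H = \langle \gamma \rangle$, then
$a = a'$ and $y = y'$ lie in $Q \cap \QQ(i) = (1+i)\ZZ[i]$. So
$a'\,\overline{y'} \in 2\ZZ[i]$, and again $\kappa(f) \in 4\ZZ[i]$.
\end{proof}

\begin{prop} \label{prop:not-qt}
For every $v \in W^\Delta$, the map of $\Delta$-lattices
\[ 2(w-1) - (v-1): P \to Q \]
is not quasi-trivial.
\end{prop}
\begin{proof}
The value of $\kappa$ on this map is $2i - 1 - \kappa(v)$. For
$\kappa(v) = 1, i, -1, -i$ it equals
\[ 2i-2, \qquad i-1, \qquad 2i, \qquad 3i-1, \]
respectively. None of these lies in $4\ZZ[i]$, so Lemma \ref{lemm:mod-4} applies.
\end{proof}

\section{Norms in the normalizer of a torus}
\label{sec:normalizer}

Fix a field $F$. Let $V$ be the hyperbolic quadratic space over $F$ with basis
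$\epsilon_{\pm 1}, \dots, \epsilon_{\pm n}$, where $\epsilon_a$ is paired with
$\epsilon_{-a}$. Put $G_0 = \Spin(V)$, so that $\bar G_0 = \PGO^+(V)$. Since $n$
is even, the centre of $G_0$ is $\mu \iso \mu_2 \times \mu_2$. It is unchanged by
all the twists below, which are inner.

The diagonal tori of $G_0$ and $\bar G_0$ have character lattices $P$ and $Q$,
and $\epsilon_{\pm a}$ has weight $\pm e_a$. Let $W$ permute the basis of $V$ in
the same way as it permutes these weights. This defines a homomorphism
$W \to \SO(V)(F) \to \bar G_0(F)$, which lifts $W$ to the normalizer of the
diagonal torus.

Choose a finitely generated extension $k_0/F$ which has a Galois extension with
group $\Delta \times \ZZ/2$. For example, let this group permute freely the
variables of a rational function field over $F$, and let $k_0$ be the fixed
field. We obtain a $\Delta$-extension $E_0/k_0$ and a quadratic extension
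$l_0/k_0$ not contained in $E_0$. Let $G_1$ be the twist of $G_0$ by the cocycle
\[ \Gamma_{k_0} \to \Delta \subset W \to \bar G_0(F). \]
The diagonal tori become maximal tori $T \subset G_1$ and
$\bar T \subset \bar G_1$. They are split by $E_0$, and their character lattices
are the $\Delta$-lattices $P$ and $Q$ of Section \ref{sec:lattice}. We write
$q: T \to \bar T$ for the projection. The Galois group acts on $W$ by
conjugation through $\Delta$. So over any regular extension of $k_0$, the group
of rational points of the Weyl group is $W^\Delta$.

For $v \in W^\Delta$, the elements of the normalizer of $T$ in $G_1$ which lie
over $v$ form a $T$-torsor. It is geometrically integral. We replace $k_0$ by the
function field of the product of these finitely many torsors, and $E_0, l_0$ by
their composita with this regular extension. We may therefore assume that
\emph{every $v \in W^\Delta$ has a lift $\dot v \in G_1(k_0)$ normalizing $T$}.
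The formula $t \mapsto \dot v^{-1} t \dot v t^{-1}$ defines an endomorphism of
$T$ which is trivial on $\mu$. It induces a morphism of $k_0$-tori
\[ c_v: \bar T \to T, \qquad\text{with}\qquad c_v^* = v - 1: P \to Q. \]

Let $k/k_0$ be a regular extension and $\eta \in H^1(k, \bar T)$. We choose a
cocycle $(\eta_s)$ representing $\eta$, and write $G_\eta$ for the twist of
$(G_1)_k$ by it. Twisting changes neither the torus $T$ nor the Galois action on
$W$.

\begin{lemm} \label{lemm:lifts}
Let $v \in W^\Delta$ and let $k'/k$ be a field extension.
\begin{enumerate}[(i)]
\item If $(qc_v)_*\eta$ vanishes over $k'$, then there is an element of
  $\bar G_\eta(k')$ which normalizes $\bar T$ and lies over $v$.
\item If $h \in \bar G_\eta(k')$ normalizes $\bar T$ and lies over $v$, then the
  image of $\partial h$ in $H^1(k', T)$ is $(c_v)_*\eta|_{k'}$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $X_v \subset G_\eta$ be the right $T$-torsor of elements of the normalizer
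lying over $v$. For the twisted Galois action, $s \in \Gamma_k$ sends $\dot v$ to
$\eta_s \dot v \eta_s^{-1} = \dot v\, c_v(\eta_s)$. So the class of $X_v$ is
$(c_v)_*\eta$. The image of $X_v$ in $\bar G_\eta$ is a $\bar T$-torsor with
class $(qc_v)_*\eta$, which proves (i). For (ii), a lift $\tilde h$ of $h$ to
$G_\eta(k'_s)$ is a point of $X_v$. The cocycle
$s \mapsto \tilde h^{-1} s(\tilde h)$ thus represents both $\partial h$ and the
class of $X_v$.
\end{proof}

\begin{prop} \label{prop:normalizer}
There are a finitely generated regular extension $k/k_0$, a quadratic field
extension $l/k$, a class $\eta \in H^1(k,\bar T)$ and an element
$g \in \bar G_\eta(l)$ with the following properties.
\begin{enumerate}[(i)]
\item The element $g$ normalizes $\bar T$ and lies over $w$.
\item There is no $h \in \bar G_\eta(k)$ which normalizes $\bar T$ and satisfies
  $\partial h = \cor_{l/k}(\partial g)$.
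\end{enumerate}
\end{prop}
\begin{proof}
Consider $p = qc_w: \bar T \to \bar T$. Then $p^* = w-1: Q \to Q$, so $2p^*$ is
quasi-trivial by Lemma \ref{lemm:lattice-basics}(ii). Let $k$, $l$ and $\eta$ be
given by Proposition \ref{prop:split-in-degree-two}. As $p_*\eta$ vanishes over
$l$, Lemma \ref{lemm:lifts}(i) provides an element $g$ satisfying (i).

By Lemma \ref{lemm:lifts}(ii), the image of $\partial g$ in $H^1(l,T)$ is the
restriction of $(c_w)_*\eta$. Hence the image of $\cor_{l/k}(\partial g)$ in
$H^1(k,T)$ is $2(c_w)_*\eta$. Suppose that an element $h$ as in (ii) exists. It
lies over some $v \in W^\Delta$, and Lemma \ref{lemm:lifts}(ii) gives
\[ 2(c_w)_*\eta = (c_v)_*\eta. \]
Now apply Proposition \ref{prop:split-in-degree-two}(ii) to the morphism
$f: \bar T \to T$, $t \mapsto c_w(t)^2 c_v(t)^{-1}$. We find that
$f^* = 2(w-1) - (v-1)$ is quasi-trivial. This contradicts Proposition
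\ref{prop:not-qt}.
\end{proof}

\section{Specialization}
\label{sec:specialization}

For the rest of the article $k$, $l$, $\eta$ and $g$ are as in Proposition
\ref{prop:normalizer}.

Let $V_a \subset V$ be the plane spanned by $\epsilon_a$ and $\epsilon_{-a}$.
Define commuting involutions $\iota_1, \dots, \iota_m \in \SO(V)(F)$ as follows.
The element $\iota_1$ acts on $V_a$ by $(-1)^a$. For $2 \le j \le m$, the element
$\iota_j$ acts by $-1$ on $V_{2j-1} \oplus V_{2j}$ and by $1$ on the other
planes. The joint eigenspaces of the $\iota_j$ are exactly $V_1, \dots, V_n$.

Conjugation by $\gamma$ fixes every $\iota_j$. Conjugation by $w$ sends $\iota_1$
to $-\iota_1$ and fixes the others. So the image $z_j$ of $\iota_j$ in $\bar G_0$
is fixed by $\Delta$, and defines a rational point
\[ z_j \in \bar T(k) \subset \bar G_\eta(k). \]
Since $g$ lies over $w$, it commutes with every $z_j$.

\begin{lemm} \label{lemm:centralizer}
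An element of $\bar G_\eta(k)$ which commutes with $z_1, \dots, z_m$ normalizes
$\bar T$.
\end{lemm}
\begin{proof}
Over $k_s$ the element is represented by a similitude $x$ of $V_{k_s}$, with
$x \iota_j x^{-1} = \pm \iota_j$ for all $j$. Thus $x$ permutes the planes $V_a$,
and hence the isotropic lines contained in them. These lines are spanned by the
basis vectors. So $x$ normalizes the diagonal torus.
\end{proof}

We twist $\End(V)$ and its adjoint involution by the cocycles which define
$G_\eta$. This gives a central simple $k$-algebra with orthogonal involution
$(A,\sigma)$, and $\bar G_\eta$ is the identity component of $\Aut(A,\sigma)$.
In particular each $z_j$ is an automorphism of $A$.

\begin{lemm} \label{lemm:anisotropic}
Let $x \in A$ be nonzero, and suppose that $z_j(x) \in k^\times x$ for all $j$.
Then $\sigma(x)x \ne 0$.
\end{lemm}
\begin{proof}
View $x$ as an endomorphism of $V_{k_s}$, and let $U \ne 0$ be its image. The
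hypothesis implies that $U$ is stable under every $\iota_j$. So $U$ is the direct
sum of its intersections with the planes $V_a$.

Suppose that $\sigma(x)x = 0$. Then $U$ is totally isotropic. It is therefore
spanned by basis vectors, whose weights form a nonempty set
$\Sigma \subset \{\pm e_1, \dots, \pm e_n\}$ containing no pair of opposite
elements. For $s \in \Gamma_k$ we have $x = y_s\, s(x)\, y_s^{-1}$, where $y_s$ is
the product of a diagonal similitude and the permutation matrix of the image of
$s$ in $\Delta$. Hence $U = y_s\, s(U) = y_s U$. Since $\Gamma_k \to \Delta$ is
surjective, $\Sigma$ is stable under $\Delta$. The sum of the elements of
$\Sigma$ is then a nonzero element of $P^\Delta$, which contradicts Lemma
\ref{lemm:lattice-basics}(i).
\end{proof}

Let $t_1, \dots, t_m$ be independent variables, let $r_j = \sqrt{t_j}$, and put
\[ K = k(t_1, \dots, t_m), \qquad K' = k(r_1, \dots, r_m). \]
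Let $s_j \in \Gal(K'/K)$ be the automorphism which changes the sign of $r_j$ and
fixes the other $r$'s. The assignment $s_j \mapsto z_j$ defines a homomorphism
\[ \theta: \Gamma_K \to \Gal(K'/K) \to \bar T(k). \]
We let $G$ be the twist of $(G_\eta)_K$ by $\theta$. It is a simply connected
$K$-group of inner type $D_n$. By construction $G_{K'} = (G_\eta)_{K'}$, and
\begin{equation} \label{eq:points}
  \bar G(K) = \{ h \in \bar G_\eta(K') \mid s_j(h) = z_j h z_j^{-1}
  \text{ for all } j \}.
\end{equation}

\begin{prop} \label{prop:specialization}
Let $u \in H^1(k,\mu)$, and suppose that $u|_K = \partial_G h$ for some
$h \in \bar G(K)$. Then $u = \partial h_0$ for some $h_0 \in \bar G_\eta(k)$ which
normalizes $\bar T$.
\end{prop}
\begin{proof}
Let $\OO \subset K'$ be the ring of the valuation which sends a polynomial in
$r_1, \dots, r_m$ to its lexicographically least exponent in $\ZZ^m$. It contains
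$k$ and has residue field $k$. Each $s_j$ preserves $\OO$ and acts trivially on
the residue field.

\paragraph{Step 1.} \emph{The element $h$ lies in $\bar G_\eta(\OO)$, and its
reduction $h_0$ normalizes $\bar T$.}
By the Skolem--Noether theorem, $h = \Int(x)$ for an invertible element
$x \in A \otimes_k K'$. Since $h$ commutes with $\sigma$, the element
$\lambda = \sigma(x)x$ is a scalar. Write $x$ in a $k$-basis of $A$ and divide by
a coordinate of least valuation. Then $x \in A \otimes_k \OO$, its reduction
$x_0 \in A$ is nonzero, and $\lambda \in \OO$.

By \eqref{eq:points} we have $s_j(x) = \lambda_j z_j(x)$ with
$\lambda_j \in K'^\times$. Both $s_j(x)$ and $z_j(x)$ are integral with nonzero
reduction, so $\lambda_j \in \OO^\times$. Reducing, we get
\begin{equation} \label{eq:semi}
  z_j(x_0) \in k^\times x_0 \quad\text{for all } j.
\end{equation}
Lemma \ref{lemm:anisotropic} shows that $\sigma(x_0)x_0 \ne 0$, that is,
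$\lambda \in \OO^\times$. Hence $x^{-1} = \lambda^{-1}\sigma(x)$ is integral, and
$h$ is an $\OO$-point of $\Aut(A,\sigma)$. It lies in the identity component
because this holds generically. Its reduction $h_0 = \Int(x_0)$ commutes with the
$z_j$ by \eqref{eq:semi}, so it normalizes $\bar T$ by Lemma
\ref{lemm:centralizer}.

\paragraph{Step 2.} \emph{We have $\partial h_0 = u$.}
The preimage of $h \in \bar G_\eta(\OO)$ in $G_\eta$ is a $\mu$-torsor over $\OO$.
Its special fibre has class $\partial h_0$. Its generic fibre has class
$u|_{K'}$, because $G_{K'} = (G_\eta)_{K'}$. Now $\mu \iso \mu_2 \times \mu_2$,
and
\[ H^1(\OO, \mu_2) = \OO^\times/\OO^{\times 2} \to
   K'^\times/K'^{\times 2} = H^1(K',\mu_2) \]
is injective. So the torsor has class $u|_\OO$, and its special fibre has class
$u$.
\end{proof}

\section{The counterexample}
\label{sec:counterexample}

We keep the group $G$ over $K$ from the previous section, and put
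$L = l(t_1, \dots, t_m)$. This is a quadratic extension of $K$. The element
$g \in \bar G_\eta(l)$ commutes with the values of $\theta$, so it is also a
point of $\bar G(L)$.

\begin{prop} \label{prop:degree-two}
We have $\cor_{L/K}(\partial_G g) \notin \partial_G \bar G(K)$.
\end{prop}
\begin{proof}
Let $\tilde g \in G_\eta(l_s)$ be a lift of $g$. The class
$\partial_{G_\eta} g$ is represented by $a_s = \tilde g^{-1} s(\tilde g) \in \mu$.
The class $\partial_G g$ is represented by the cocycle
\[ s \mapsto \tilde g^{-1}\, \theta_s\, s(\tilde g)\, \theta_s^{-1}
   = c_w(\theta_s)\, a_s \qquad (s \in \Gamma_L). \]
Since $w$ fixes $\theta_s \in \bar T$, we have $c_w(\theta_s) \in \mu$. So
$s \mapsto c_w(\theta_s)$ defines a class $\rho \in H^1(K,\mu)$, and
\[ \partial_G g = \rho|_L + (\partial_{G_\eta} g)|_L. \]
Put $u = \cor_{l/k}(\partial_{G_\eta} g)$. We have $L = l \otimes_k K$, and $\mu$
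has exponent $2$. Therefore
\[ \cor_{L/K}(\partial_G g) = 2\rho + u|_K = u|_K. \]
If this class were in $\partial_G \bar G(K)$, then Proposition
\ref{prop:specialization} would contradict Proposition
\ref{prop:normalizer}(ii).
\end{proof}

To pass to other degrees we use the theorem of Fedorov and Panin \cite{FP}: over
a regular local ring containing an infinite field, a torsor under a reductive
group scheme is trivial if it is trivial over the fraction field.

\begin{prop} \label{prop:all-degrees}
For every $d \ge 2$ there are a finitely generated extension $K_d/K$, a separable
field extension $L_d/K_d$ of degree $d$, and an element $g_d \in \bar G(L_d)$
such that
\[ \cor_{L_d/K_d}(\partial g_d) \notin \partial \bar G(K_d). \]
\end{prop}
\begin{proof}
Let $Z \subset \mathbb{A}^d_K$ be the variety of monic separable polynomials of
degree $d$, and let $Z' \to Z$ be the finite \'etale cover of degree $d$ whose
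fibre over a polynomial is its scheme of roots. The scheme $Z'$ is integral. Let
$Y \to Z$ be the Weil restriction of $\bar G \times Z'$ along $Z' \to Z$. It is
smooth, with geometric fibres isomorphic to $\bar G^d$. So $Y$ and
$Y' = Y \times_Z Z'$ are smooth integral $K$-varieties. Let $K_d$ and $L_d$ be
their function fields, and let $g_d \in \bar G(Y')$ be the tautological point.

The class $u_Y = \cor_{Y'/Y}(\partial g_d) \in H^1(Y,\mu)$ induces a $G$-torsor
$X$ over $Y$. Suppose that $u_Y|_{K_d} \in \partial \bar G(K_d)$. By
\eqref{eq:exact}, $X$ is generically trivial. As $K$ is infinite, the theorem of
Fedorov and Panin shows that the fibre of $X$ at every point of $Y(K)$ is
trivial.

Since $K$ is infinite, the \'etale algebra $L \times K^{d-2}$ is defined by a
polynomial in $Z(K)$. This polynomial and the point
$(g,1,\dots,1) \in \bar G(L \times K^{d-2})$ give a point of $Y(K)$.
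Corestriction commutes with base change, so the value of $u_Y$ at this point is
$\cor_{L/K}(\partial_G g)$. By Proposition \ref{prop:degree-two} and
\eqref{eq:exact}, the corresponding fibre of $X$ is not trivial. This is a
contradiction.
\end{proof}

\begin{thm} \label{thm:final}
Let $F$ be a field of characteristic different from $2$, let $n \ge 4$ be even
and let $d \ge 2$. There exist a finitely generated extension $K_d/F$, a
separable field extension $L_d/K_d$ of degree $d$, a connected reductive
$K_d$-group $R$ whose derived group is simply connected of inner type $D_n$, and
a homomorphism $\phi: R \to \Gm \times \Gm$, such that
\[ N_{L_d/K_d}\big(\phi(R(L_d))\big) \not\subset \phi(R(K_d)). \]
\end{thm}
\begin{proof}
Take $K_d$, $L_d$ and $g_d$ from Proposition \ref{prop:all-degrees}. Put
$C = \Gm \times \Gm$, identify $\mu$ with the $2$-torsion subgroup of $C$, and
define
\[ R = (G_{K_d} \times C)/\mu, \qquad \phi(x,c) = c^2, \]
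where $\mu$ is embedded diagonally. The group $R$ is connected and reductive,
with derived group $\ker \phi = G_{K_d}$.

Let $E/K_d$ be a field extension. For $c \in C(E)$, write $[c] \in H^1(E,\mu)$ for
its Kummer class. The fibre $\phi^{-1}(c)$ is the $G$-torsor induced by $[c]$. By
\eqref{eq:exact} we obtain
\[ c \in \phi(R(E)) \iff [c] \in \partial \bar G(E). \]
By Kummer theory there is $c \in C(L_d)$ with $[c] = \partial g_d$. Then
$c \in \phi(R(L_d))$, whereas
\[ [N_{L_d/K_d}(c)] = \cor_{L_d/K_d}(\partial g_d) \notin \partial \bar G(K_d). \]
Hence $N_{L_d/K_d}(c) \notin \phi(R(K_d))$.
\end{proof}

\begin{rmk}
The group $G$ is the spin group of a central simple algebra of degree $2n$ with
an orthogonal involution of trivial discriminant, namely the twist of
$(A,\sigma)$ by $\theta$. The group $R$ is its extended Clifford group, in the
sense of \cite[\S 13.B]{KMRT}.
\end{rmk}

\appendix

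\section{Recollections on generic torsors}
\label{sec:app}

The following lemma is known in substance; compare
\cite{CTS, merkurjev-periods}. We prove it in the form used above.

\begin{lemm} \label{lemm:generic}
Let $E/k_0$ be a finite Galois extension with group $\Gamma$, and let $S$ be a
$k_0$-torus split by $E$. There are a finitely generated regular extension
$k/k_0$ and a class $\tau \in H^1(k,S)$ with the following property. If
$f: S \to T$ is a morphism of $k_0$-tori split by $E$ and $f_*\tau = 0$, then
$f^*: \hat T \to \hat S$ is a quasi-trivial map of $\Gamma$-lattices.
\end{lemm}
\begin{proof}
Choose a surjection from a permutation lattice onto $\hat S$. It defines an
embedding of $S$ into a torus $U$. The torus $U_E$ is the open torus of an affine
space $\mathbb{A}^N_E$, on which $S_E$ acts diagonally and whose coordinates are
permuted by $\Gamma$. Let $k$ be the function field of $U/S$, and let $\tau$ be
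the class of the generic fibre of $U \to U/S$.

Suppose that $f_*\tau = 0$. A trivialization of the induced $T$-torsor gives a
rational map $\varphi: U \dashrightarrow T$ over $k_0$ with
$\varphi(xs) = \varphi(x)f(s)$ for $s \in S$. For $\chi \in \hat T$, the function
$\chi \circ \varphi$ on $\mathbb{A}^N_E$ is then semi-invariant under $S_E$, of
weight $f^*\chi$.

Let $\mathcal{D}$ be the set of prime divisors of $\mathbb{A}^N_E$ which occur in
the divisor of $\chi \circ \varphi$ for some $\chi$. It is finite, because
$\hat T$ is finitely generated, and it is stable under $\Gamma$. We obtain a
$\Gamma$-equivariant homomorphism
\[ \hat T \to \ZZ[\mathcal{D}], \qquad
   \chi \mapsto \operatorname{div}(\chi \circ \varphi). \]
These divisors are invariant under $S_E$. As $S_E$ is connected, so is each
$D \in \mathcal{D}$. An irreducible polynomial $h_D$ defining $D$ is therefore
semi-invariant, of some weight $\omega(D) \in \hat S$. The weight does not depend
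on the choice of $h_D$, so $\omega: \ZZ[\mathcal{D}] \to \hat S$ is
$\Gamma$-equivariant.

Finally, if $\operatorname{div}(\chi \circ \varphi) = \sum m_D D$, then
$\chi \circ \varphi$ is a constant multiple of $\prod h_D^{m_D}$. Comparing
weights gives $f^*\chi = \sum m_D\, \omega(D)$. Thus $f^*$ factors through the
permutation lattice $\ZZ[\mathcal{D}]$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bachmann} T.~Bachmann.
Some remarks on units in Grothendieck--Witt rings.
\emph{J. Algebra} 499 (2018).

\bibitem{BM} P.~Barquero and A.~Merkurjev.
Norm principle for reductive algebraic groups.
In \emph{Algebra, Arithmetic and Geometry (Mumbai, 2000)}, Tata Inst. Fund. Res.,
2002.

\bibitem{bhaskhar} N.~Bhaskhar.
On Serre's injectivity question and norm principle.
\emph{Comment. Math. Helv.} 91 (2016).

\bibitem{BCM} N.~Bhaskhar, V.~Chernousov and A.~Merkurjev.
The norm principle for type $D_n$ groups over complete discretely valued fields.
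\emph{Trans. Amer. Math. Soc.} 372 (2019).

\bibitem{CTS} J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc.
Principal homogeneous spaces under flasque tori: applications.
\emph{J. Algebra} 106 (1987).

\bibitem{FP} R.~Fedorov and I.~Panin.
A proof of the Grothendieck--Serre conjecture on principal bundles over regular
local rings containing infinite fields.
\emph{Publ. Math. IH\'ES} 122 (2015).

\bibitem{gille-nonrational} P.~Gille.
Examples of non-rational varieties of adjoint groups.
\emph{J. Algebra} 193 (1997).

\bibitem{gille-R} P.~Gille.
La R-\'equivalence sur les groupes alg\'ebriques r\'eductifs d\'efinis sur un
corps global.
\emph{Publ. Math. IH\'ES} 86 (1997).

\bibitem{GP} P.~Gille and A.~Pianzola.
Torsors, reductive group schemes and extended affine Lie algebras.
\emph{Mem. Amer. Math. Soc.} 226 (2013).

\bibitem{KMRT} M.-A.~Knus, A.~Merkurjev, M.~Rost and J.-P.~Tignol.
\emph{The Book of Involutions}.
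Amer. Math. Soc. Colloquium Publications 44, 1998.

\bibitem{merkurjev-NP} A.~Merkurjev.
A norm principle for algebraic groups.
\emph{St. Petersburg Math. J.} 7 (1996).

\bibitem{merkurjev-periods} A.~Merkurjev.
Periods of principal homogeneous spaces of algebraic tori.
Preprint.

\bibitem{MT} A.~Merkurjev and J.-P.~Tignol.
The multipliers of similitudes and the Brauer group of homogeneous varieties.
\emph{J. Reine Angew. Math.} 461 (1995).

\bibitem{QT} A.~Qu\'eguiner-Mathieu and J.-P.~Tignol.
Outer automorphisms of classical algebraic groups.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).

\bibitem{RY} Z.~Reichstein and B.~Youssin.
Essential dimensions of algebraic groups and a resolution theorem for
$G$-varieties, with an appendix by J.~Koll\'ar and E.~Szab\'o.
\emph{Canad. J. Math.} 52 (2000).

\bibitem{soofiani} A.~Soofiani.
Preprint on the norm principle for spinor groups of skew-hermitian forms over
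complete discretely valued fields.

\end{thebibliography}

\end{document}
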